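\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\ag}{\widehat{\mathfrak{g}}}
\newcommand{\ah}{\widehat{\mathfrak{h}}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\Vk}{\mathsf{V}^{\kk}(\g)}
\newcommand{\Lk}{\mathsf{L}_{\kk}(\g)}
\newcommand{\Wk}{\mathsf{W}^{\kk}(\g,f)}
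\newcommand{\catW}{\widehat{\mathscr{W}}_{\kk}}
\newcommand{\qH}{\mathrm{qH}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\gh}{\mathrm{gh}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}

\begin{document}

\title{Reduction functors on weight modules: a Borel--Weil--Bott theorem in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum hamiltonian reduction is well understood on certain categories of highest-weight modules.
Conformal field theory at fractional level needs the larger category of weight modules, which contains relaxed modules and their spectral flows.
We compute the principal reduction of every simple weight module of every admissible-level simple affine vertex-operator algebra.
It is zero, or a simple module in a single cohomological degree that counts walls between two alcoves.
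We also show that reduction is left exact, but not right exact, on weight modules of finite length.
The method extends to other nilpotent elements.
It proves the Kac--Roan--Wakimoto irreducibility conjecture for admissible modules when the nilpotent is principal in a Levi subalgebra and the positive roots are chosen compatibly.
It also shows that this conjecture is false in general.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\g$ be a complex simple Lie algebra, $\Vk$ its universal affine vertex-operator algebra of level $\kk$ and $\Lk$ the simple quotient.
A nilpotent $f \in \g$ and a good grading determine a W-algebra $\Wk$, along with reduction functors $\qH^p$, $p \in \ZZ$, from $\Vk$-modules to $\Wk$-modules \cite{FF90,KRW03}.
Most of what is known about modules of W-algebras has been obtained through these functors.

For highest-weight modules, the guiding problem is a conjecture of Kac, Roan and Wakimoto \cite[Conj.~3.3B]{KRW03}, which generalises one of Frenkel, Kac and Wakimoto \cite{FKW92}.
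It asserts that the total cohomology $\qH^{\bullet}(L)$ of an admissible highest-weight module $L$ is zero or simple.
Arakawa proved exactness and irreducibility theorems on category $\mathscr{O}$ for minimal $f$ \cite{Ara05} and for the principal ``minus'' reduction \cite{Ara07}.
For other nilpotents, he treated a parabolic subcategory \cite{Ara11} and proved exactness on ordinary modules \cite{Ara15}.
In general, however, higher cohomology appears.
For principal $f$, Dhillon determined it for all spectral flows of admissible highest-weight modules, using D-modules on affine flag varieties \cite{Dhi21}.

Applications to conformal field theory require the category $\catW$ of weight modules, whose simple objects are generically not highest-weight for any choice of positive roots \cite{FT01,KR22}.
Much less is known here.
Kawasetsu related certain relaxed modules in type A to minimal reductions \cite{Kaw21}.
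For $\sltwo$, following work of Siu \cite{Siu19}, the reductions of the standard modules were found in \cite{ACGY21}.
Fasquel, Fursman and Ridout recently rederived them by composing reduction with inverse reduction, and extended the computation to projectives \cite{FFR26}.
Their paper leaves open the costandard $\sltwo$-modules, all cases of higher rank, and the question of how far reduction is from being exact.
We address all three.

\subsection{Results}

A real affine root $\beta = \alpha + n\delta$ defines an affine function $\beta(x) = \alpha(x)+n$ on the real Cartan subalgebra $\h_{\RR}$.
Every simple weight module $M$ is a quotient of a module induced from a cuspidal module of a finite-dimensional Levi subalgebra.
The parabolic subalgebra is specified by a point $x \in \h_{\RR}$, and the central character of the cuspidal module by a $\rho$-shifted weight $\lambda$.
We call $(x,\lambda)$ a \emph{label} of $M$ (see Section~\ref{sec:alcoves}).
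For instance, a highest-weight module has $x$ in the fundamental alcove, a simple fully relaxed $\sltwo$-module has $x=0$, and spectral flow translates $x$.

Let $\qH_-$ be the principal minus reduction, which constrains the zero modes of the simple root vectors $e^{\alpha_i}$.

\begin{theorem}[see Theorem~\ref{thm:principal}] \label{main:principal}
Let $\kk$ be admissible and let $M$ be a simple weight $\Lk$-module with label $(x,\lambda)$.
Then, $\qH_-^{\bullet}(M) \ne 0$ if and only if
\begin{enumerate}
\item $\alpha_i(x) \le 0$ for all $i$,
\item every root vanishing at $x$ is one of the $\pm\alpha_i$, and
\item $\langle \lambda, \alpha^{\vee} \rangle \notin \ZZ$ for every root $\alpha$ of $\g$.
\end{enumerate}
In this case, $\qH_-^{\bullet}(M)$ is a simple module concentrated in degree
\begin{equation} \label{eq:maindegree}
p = \# \{ \beta \mid \beta(0) > 0 > \beta(x) \ \text{and}\ \langle \lambda, \beta^{\vee} \rangle \notin \ZZ \}.
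\end{equation}
\end{theorem}

\noindent As in the Borel--Weil--Bott theorem, the simple module is found by reflecting $\lambda$ into a dominant chamber.
The exactness question has the following answer, in which $\catW$ consists of finite-length $\Vk$-modules and the level need not be admissible.

\begin{theorem}[see Section~\ref{sec:exact}] \label{main:exact}
Let $\kk \ne 0, -\mathsf{h}^{\vee}$.
\begin{enumerate}
\item On $\catW$, we have $\qH_-^p = 0$ for all $p<0$. Thus, $\qH_-^0$ is left exact.
\item On objects of $\catW$ with conformal weights bounded below, $\qH_-^p = 0$ for all $p \ne 0$. There, $\qH_-^0$ is exact and sends each simple module to a simple module or to zero.
\item On $\catW$, the functor $\qH_-^0$ is not right exact and $\qH_-^p \ne 0$ for every $p \ge 0$. For $\kk$ admissible, the same holds for $\Lk$-modules, unless reduction annihilates all of those in $\catW$.
\end{enumerate}
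\end{theorem}

Our method is not tied to principal nilpotents.
Recall that $f$ has \emph{standard Levi type} if it is principal in a Levi subalgebra.
This holds for every nilpotent of $\mathfrak{sl}_n$.

\begin{theorem}[see Corollary~\ref{cor:KRW} and Theorem~\ref{thm:G2}] \label{main:KRW}
Let $f$ have standard Levi type, with any good grading, and choose the positive roots as in \eqref{eq:positive}.
Then, the reduction of an admissible highest-weight module is zero or is simple and concentrated in one explicitly given degree.
On the other hand, the Kac--Roan--Wakimoto conjecture fails for the subregular nilpotent of $G_2$.
\end{theorem}

\noindent The first statement is a special case of Theorem~\ref{thm:BWB}, which also covers spectral flows.
For a class of nilpotents that includes the hook types of $\mathfrak{sl}_n$, hence both non-zero orbits of $\mathfrak{sl}_3$, Theorem~\ref{thm:hook} again computes the reduction of every simple weight module.
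The costandard $\sltwo$-modules are settled in Corollary~\ref{cor:costandard}.
For the remaining nilpotents, we do not determine the reductions of all simple weight modules.

The proofs rest on a simple observation: reduction annihilates any module on which a mode that is gauged to zero acts invertibly.
Localising at such a mode moves a module across a wall and changes its reduction only by a shift in degree.
Localising at a mode that is constrained to be non-zero does not change the reduction at all, and this disposes of the relaxed directions.

The wall-crossing functors are the twisting functors of Arkhipov \cite{Ark04}.
The idea of using them to compare spectrally flowed reductions is taken from \cite{Dhi21}, where it is traced to \cite{FG06}.
For principal $f$, Theorem~\ref{thm:BWB} is Dhillon's theorem, of which we obtain an elementary proof.
Twisted localisation is due to Mathieu \cite{Mat00}.

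\subsection{Structure of the paper}

Section~\ref{sec:prelim} reviews reduction, weight modules, localisation and spectral flow.
Section~\ref{sec:base} treats a distinguished alcove, for which reduction is exact.
Section~\ref{sec:walls} transports this result to other alcoves and shows that reduction commutes with twisted localisation.
The applications are collected in Section~\ref{sec:apps}.
Section~\ref{sec:base} uses an unbounded filtration, whose convergence is proved in Appendix~\ref{app:conv}.
The cohomology of its associated graded complex is computed in Appendix~\ref{app:cohom}.

\subsection{Notation}

Let $\h$ be a Cartan subalgebra of $\g$, with roots $\Delta$ and root vectors $e^{\alpha}$, and let $\kappa$ be the normalised Killing form.
Set $\ag = \g[t^{\pm1}] \oplus \CC K \oplus \CC d$, $\ah = \h \oplus \CC K \oplus \CC d$ and $u_n = u \otimes t^n$.
A \emph{root} of $\ag$ always means a real root $\beta = \alpha + n\delta$, and we write $e_{\beta} = e^{\alpha}_n$.
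It is \emph{integral} for $\lambda \in \ah^*$ if $\langle \lambda, \beta^{\vee} \rangle \in \ZZ$.
All $\ag$-modules are smooth and of level $\kk \ne 0, -\mathsf{h}^{\vee}$.
(Nothing is lost at admissible levels, as $\mathsf{L}_0(\g) = \CC$.)
Duals of graded spaces are graded duals.

\section{Preliminaries} \label{sec:prelim}

\subsection{Quantum hamiltonian reduction}

Let $\xi \in \h$ define a good grading $\g = \bigoplus_{j \in \frac12\ZZ} \g_j$ for $f$.
This means that $f \in \g_{-1}$ and that the centraliser $\g^f$ lies in $\g_{\le0}$.
Put $\Delta_j = \{\alpha \mid \alpha(\xi) = j\}$ and $\fa = \g_{>0}[t^{\pm1}]$.
Define a linear functional $\chi$ on $\ag$ by $\chi(u_n) = \kappa(f,u)\,\delta_{n,-1}$ and $\chi(K) = \chi(d) = 0$.

Let $\Lambda$ be the fermionic ghost system with generators $\varphi^{\alpha}$ and $\varphi^{\alpha,*}$, $\alpha \in \Delta_{>0}$.
Let $\mathsf{G}$ be the bosonic ghost system with generators $\Phi^{\alpha}$, $\alpha \in \Delta_{1/2}$, satisfying $\Phi^{\alpha}(z) \Phi^{\alpha'}(w) \sim \kappa(f,[e^{\alpha},e^{\alpha'}])/(z-w)$.
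For $\alpha \in \Delta_{\ge1}$, let $\Phi^{\alpha}$ be the constant field $\kappa(f,e^{\alpha})$.
Following \cite{KRW03}, $\qH^{\bullet}(M)$ is the cohomology of $C(M) = M \otimes \Lambda \otimes \mathsf{G}$ with respect to the zero mode $\D$ of
\begin{equation} \label{eq:Q}
Q = \sum_{\alpha \in \Delta_{>0}} (e^{\alpha} + \Phi^{\alpha}) \varphi^{\alpha,*}
- \frac12 \sum_{\alpha,\alpha',\alpha'' \in \Delta_{>0}} c^{\alpha,\alpha'}_{\alpha''} {:}\varphi^{\alpha''} \varphi^{\alpha,*} \varphi^{\alpha',*}{:}.
\end{equation}
Here, the $c^{\alpha,\alpha'}_{\alpha''}$ are the structure constants of $\g_{>0}$, while $\varphi$ and $\varphi^*$ have ghost number $-1$ and $1$.
For $\beta = \alpha+n\delta$, write $\varphi_{\beta} = \varphi^{\alpha}_{(n)}$, $\varphi^*_{\beta} = \varphi^{\alpha,*}_{(-n-1)}$ and $\Phi_{\beta} = \Phi^{\alpha}_{(n)}$.

Each $u \in \g$ has a dressed current $J^u = u + \sum c^{u,\alpha}_{\alpha'} {:}\varphi^{\alpha'} \varphi^{\alpha,*}{:}$, where $c^{u,\alpha}_{\alpha'}$ is the coefficient of $e^{\alpha'}$ in $[u,e^{\alpha}]$.
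We write $J_{\beta} = e_{\beta} + e_{\beta}^{\gh}$ for the mode corresponding to $e_{\beta}$.
The following facts are proved in \cite[Secs.~2 and~4]{KW04}.
\begin{itemize}
\item[(W1)] If $\alpha \in \Delta_{>0}$, then $\D \varphi_{\beta} + \varphi_{\beta} \D = J_{\beta} + \Phi_{\beta}$. For a $\ZZ$-grading, $J^u$ is $\D$-closed whenever $u \in \g_{>0}$ or $u \in \g_0^f$.
\item[(W2)] The modes of the $J^u$, $u \in \g_{\le0}$, span a Lie algebra together with the identity.
\item[(W3)] $\Wk = \qH^0(\Vk)$ is strongly generated by the classes of closed fields $W^u$, $u \in \g^f_{-j}$, of conformal weight $1+j$. Here, $W^u - J^u$ is a combination of normally ordered products of the $\Phi^{\alpha}$, the $J^v$ with $v \in \g_{-i}$ and $0 \le i < j$, and their derivatives. The weights of $\Phi^{\alpha}$, $\alpha \in \Delta_{1/2}$, and $J^v$ are $\frac12$ and $1+i$.
\end{itemize}

\begin{definition}
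A root $\beta = \alpha+n\delta$ is \textnormal{constrained} if $\chi(e_{\beta}) \ne 0$.
It is \textnormal{gauged} if either $\alpha \in \Delta_{\ge1}$ and $\chi(e_{\beta}) = 0$, or $\alpha \in \Delta_{1/2}$ and $n \ge 0$.
\end{definition}

\begin{lemma} \label{lem:vanish}
For every root $\beta$, the operator $e_{\beta}^{\gh}$ is locally nilpotent on $\Lambda$.
Moreover, $\qH^{\bullet}(M) = 0$ if either
\begin{enumerate}
\item $e_{\beta}$ is bijective on $M$ for some gauged $\beta$, or
\item $e_{\beta}$ is locally nilpotent on $M$ for some constrained $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give every fermionic ghost field weight $\frac12$.
Applying $e_{\beta}^{\gh}$ a total of $r$ times changes the energy by $O(r)$ and the $\h$-weight by $r\alpha$.
A state of energy $E$ contains only $O(\sqrt{E})$ fermions, so the result vanishes for large $r$.

By (W1), the sum of the commuting operators $e_{\beta}$, $e_{\beta}^{\gh}$ and $\Phi_{\beta}$ is null-homotopic.
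In each case, one summand is invertible and the other two are locally nilpotent.
The sum is thus invertible, so the complex is acyclic.
\end{proof}

\subsection{Alcoves and weight modules} \label{sec:alcoves}

For $x \in \h_{\RR}$, the eigenvalues of $d+x$ are called \emph{$x$-degrees}.
They give a decomposition $\ag = \ag_- \oplus \ag_x \oplus \ag_+$ according to sign, in which $\ag_x$ is finite-dimensional and reductive.
An $\ah$-semisimple module is \emph{bounded at $x$} if the real parts of its $x$-degrees are bounded above.
If it is also simple, then its $\ag_+$-invariants form a simple $\ag_x$-module, its \emph{top space}.

The zero set of a root is a \emph{wall}, and the components of the complement of the walls are the \emph{alcoves}.
The roots that are positive on an alcove $A$ determine a Borel subalgebra, with nilradical $\widehat{\mathfrak{n}}_A$ and Weyl vector $\rho_A$.
We normalise the latter so that $\rho_{wA} = w\rho_A$ for $w$ in the affine Weyl group.
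Let $L_A(\lambda)$ be the simple module of highest weight $\lambda - \rho_A$ for this Borel subalgebra.
We call $\lambda$ \emph{$A$-dominant} if $\langle \lambda, \beta^{\vee} \rangle \notin \ZZ_{\le0}$ for all $\beta$ that are positive on $A$.
Shifted admissible weights are dominant for the fundamental alcove.

Up to scale, $\Lambda$ has a unique vector $|A\rangle$ that is annihilated by $\varphi_{\beta}$ for $\beta$ positive on $A$, and by $\varphi^*_{\beta}$ for $\beta$ negative on $A$.
With $\beta = \alpha+n\delta$ and $\alpha \in \Delta_{>0}$, its ghost number is
\begin{equation} \label{eq:iota}
\iota(A) = \#\{\beta \mid n \ge 0,\ \beta|_A < 0\} - \#\{\beta \mid n<0,\ \beta|_A > 0\}.
\end{equation}

A \emph{weight module} is an $\ah$-semisimple module with finite-dimensional weight spaces.
We let $\catW$ be the category of finite-length $\Vk$-modules whose composition factors are weight modules, with $-d$ acting on each factor as the Sugawara zero mode.
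Jordan blocks are thus allowed.
On a simple weight module, each $e_{\beta}$ is either injective or locally nilpotent.
We call $\beta$ \emph{cuspidal} if $e_{\beta}$ and $e_{-\beta}$ are both injective, in which case both are bijective.
Cuspidal roots vanish at every point where the module is bounded.

\begin{theorem} \label{thm:known}
Let $M$ be a simple weight module.
\begin{enumerate}
\item \textnormal{\cite{FT01}} $M$ is bounded at some $x \in \h_{\RR}$.
\item \textnormal{\cite{Fer90}} After an arbitrarily small change of $x$, the roots vanishing at $x$ are precisely the cuspidal roots.
\item \textnormal{\cite{Ara16}} If $\kk$ is admissible and $L_A(\lambda)$ is an $\Lk$-module, then $\lambda$ is $A$-dominant.
\end{enumerate}
\end{theorem}

\noindent Part 2 is Fernando's parabolic induction theorem, applied to the top space.
In particular, if $M$ is bounded at $x$ and has no cuspidal roots, then $M \cong L_A(\lambda)$ with $x \in \overline{A}$.
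Part 3 is stated in \cite{Ara16} for the fundamental alcove.
It follows for all alcoves because Weyl twists and spectral flows preserve $\Lk$-modules \cite{Li97}.

Take $x$ as in part 2 and an alcove $A$ with $x \in \overline{A}$.
Choose $\lambda$ so that the top spaces of $M$ and $L_A(\lambda)$ at $x$ have the same central character.
This determines $\lambda$ up to the Weyl group $W_x$ of $\ag_x$, independently of $A$.
The pair $(x,\lambda)$ is a \emph{label} of $M$.

\subsection{Twisted localisation}

Let $y = e_{\beta}$.
Since $\ad y$ is locally nilpotent, we may form the Ore localisations $\UU(\ag)_y$ and $M_y$.
For $s \in \CC$, the formula
\begin{equation} \label{eq:Theta}
\Theta_s(X) = \sum_{i\ge0} \binom{s}{i} (\ad y)^i(X)\, y^{-i}
\end{equation}
defines an automorphism of $\UU(\ag)_y$, equal to $X \mapsto y^s X y^{-s}$ when $s \in \ZZ$ \cite{Mat00}.
The \emph{twisted localisation} $M_y^s$ is the space $M_y$ with $u \in \ag$ acting as $\Theta_s(u)$.

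\begin{lemma} \label{lem:smooth}
The module $M_y^s$ is smooth, and each mode of $\Vk$ acts on each of its vectors polynomially in $s$.
If $M$ is an $\Lk$-module, then so is $M_y^s$.
\end{lemma}
\begin{proof}
Let $X$ be a mode of $a \in \Vk$.
Then, $(\ad y)^i(X)$ is a combination of modes of vectors $e^{\alpha}_{j_1} \cdots e^{\alpha}_{j_i} a$ with $j_1,\dots,j_i \ge 0$.
These vanish for large $i$, by comparing $\h$-weights with conformal weights.
Wherever $X$ and $y^{-1}$ act, we have
\begin{equation} \label{eq:commute}
X y^{-1} = \sum_{i\ge0} y^{-i-1} (\ad y)^i(X).
\end{equation}
For $X = u_n$, only $i \le 3$ contributes to \eqref{eq:Theta} and \eqref{eq:commute}.
Hence, $\Theta_s(u_n)$ annihilates a given vector of $M_y$ for all $n$ beyond a bound that is independent of $s$.
This gives smoothness, and polynomiality follows by induction on normally ordered products.

If an ideal of $\Vk$ annihilates $M$, then it annihilates $M_y$ by \eqref{eq:commute}.
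It therefore annihilates $M_y^s$ for $s \in \ZZ$, hence for all $s$.
\end{proof}

The next lemma is Mathieu's method for removing a cuspidal root.
For affine Lie algebras, compare \cite[Thm.~3.35]{DG09} and \cite[Sec.~5]{Per26}.

\begin{lemma} \label{lem:deloc}
Let $\beta$ be cuspidal for a simple weight module $M$ and put $y = e_{\beta}$.
For some $s \in \CC$, the module $M_y^s$ has a simple submodule $M'$ such that $M \cong (M')_y^{-s}$.
Moreover, the cuspidal roots of $M'$ form a proper subset of those of $M$.
\end{lemma}
\begin{proof}
Complete $y$ to an $\sltwo$-triple $(y,h,y')$.
Then, $\Theta_s(y')y = y'y + sh - s(s-1)$.
Choose $s$ so that this is singular on some weight space, so that $y'$ has a kernel on $M_y^s$.

Fix a weight $\nu$ of $M_y^s$.
The Casimir element of the triple commutes with $y$, so it has the same finitely many eigenvalues in every weight $\nu + r\beta$.
Thus, $y'y$ is invertible in these weights for all $r \ge r_0$, say.
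If $S$ is a submodule, then $\dim S_{\nu+r\beta}$ is consequently constant for $r \ge r_0$.
If $S \ne 0$, then $S_y = M_y^s$, because the latter is simple over $\UU(\ag)_y$.
Hence, $S$ contains the whole weight space of weight $\nu+r\beta$ for large $r$, and so for $r = r_0$.

The intersection $M'$ of all non-zero submodules is therefore simple and $M'_y = M_y^s$.
It lies in the submodule on which $y'$ is locally nilpotent, so $\beta$ is not cuspidal for $M'$.
Finally, suppose that $\beta'$ is cuspidal for $M'$.
Then, the weights of $M'$, and so those of $M$, contain a doubly infinite $\beta'$-string.
If $e_{\pm\beta'}$ were locally nilpotent on $M$, then infinitely many extremal vectors with distinct Casimir eigenvalues would contribute to one weight space.
Thus, $\beta'$ is cuspidal for $M$.
\end{proof}

If $M$ is bounded at $x$, then so is $M'$, because $\beta(x)=0$.
Their top spaces have the same central character, because $\Theta_s$ fixes the centre of $\UU(\ag_x)$.

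\subsection{Spectral flow automorphisms} \label{sec:flow}

For a coweight $\mu$, let $\gamma^{\mu}(M)$ be the spectral flow of $M$ on which $e^{\alpha}_n$ acts as $e^{\alpha}_{n+\alpha(\mu)}$ does on $M$.
If $M$ is bounded at $x$, then $\gamma^{\mu}(M)$ is bounded at $x+\mu$.
For principal $f$, let $A_0$ be the alcove containing $(1-\eps)\xi$ for small $\eps>0$.
The minus reduction is
\begin{equation} \label{eq:minus}
\qH_-^p(M) = \qH^{p+\iota(A_0)}\bigl(\gamma^{\xi}(M)\bigr).
\end{equation}
For $\sltwo$, we have $\iota(A_0) = 0$ and this is the functor of \cite{FFR26}.
In general, it is the functor of \cite{FKW92,Ara07}, up to twisting by the longest element of the Weyl group.

\section{Reduction without wall-crossing} \label{sec:base}

\subsection{Base alcoves}

In this section, $f$ has standard Levi type.
We choose $\h$ so that $f$ is a sum of negative simple root vectors of a Levi subalgebra $\fl \supseteq \h$.
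This is possible for every good grading \cite[Thm.~1.1]{EK05}.
The constrained roots are then the $\alpha - \delta$, with $\alpha$ a simple root of $\fl$.
They vanish simultaneously on $\xi + \h^f_{\RR}$, where $\h^f$ is the centre of $\fl$.
Let $\mathcal{C}$ be the open cone on which they are all negative.

The roots vanishing identically on $\xi + \h^f_{\RR}$ are the $\alpha - \alpha(\xi)\delta$, with $\alpha$ a root of $\fl$.
We call them \emph{Levi roots}.
Choose a rational point $x \in \xi + \h^f_{\RR}$ at which no other root vanishes, such that
\begin{equation} \label{eq:half}
0 < \alpha(x) < 1, \quad \text{for all}\ \alpha \in \Delta_{1/2}.
\end{equation}
There is a unique alcove $A_0 \subset \mathcal{C}$ with $x \in \overline{A}_0$.
We call it a \emph{base alcove}.

\begin{theorem} \label{thm:base}
Let $A_0$ be a base alcove.
The reduction of every highest-weight module for $A_0$ is concentrated in degree $\iota(A_0)$.
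The reduction of $L_{A_0}(\lambda)$ vanishes if $\langle \lambda, \beta^{\vee} \rangle \in \ZZ_{>0}$ for some Levi root $\beta$ that is positive on $A_0$.
Otherwise, it is simple.
\end{theorem}

For principal and minimal $f$, this is due to Arakawa \cite{Ara05,Ara07}; see also the conjectures in \cite{KW08}.
We follow his strategy of comparing induced and coinduced modules.
The steps are as follows.
\begin{enumerate}
\item \textbf{Linearise the complex.} A filtration replaces $\ag$ by a Heisenberg algebra.
\item \textbf{Reduce induced and coinduced modules.} The results are generated and cogenerated, respectively, by one vector.
\item \textbf{Pass to subquotients.} An induction on degrees gives exactness, and simplicity follows.
\end{enumerate}

Decompose $\fa = \fa_- \oplus \fa_0 \oplus \fa_+$ by $x$-degree.
Then, $\fa_0$ is the nilradical of $\ag_x$ that is negative on $A_0$, and $\chi$ is a non-degenerate character of it.
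Give $\varphi_{\beta}$ and $\Phi_{\beta}$ the $x$-degree $\beta(x)$, and give $\varphi^*_{\beta}$ the degree $-\beta(x)$.
Since $\chi$ is supported in degree $0$, the differential preserves $x$-degrees.
By \eqref{eq:half}, the creation modes of $\mathsf{G}$ are precisely its modes of negative degree.
We take each $W^u$ to be homogeneous for $\h^f$, so that $W^u_{(n)}$ has the same degree as $u_n$.

Let $N$ belong to category $\mathscr{O}$ for $\ag_x$ (with respect to $A_0$) and have a single $x$-degree.
Let $\Ind N$ be the module induced from $\ag_x \oplus \ag_+$, and let $\Coind N$ be the graded module coinduced from $\ag_x \oplus \ag_-$.
As $\ag_x$-modules,
\begin{equation} \label{eq:indcoind}
\Ind N = \UU(\ag_-) \otimes N \quad \text{and} \quad \Coind N = \UU(\ag_+)^* \otimes N.
\end{equation}

\subsection{Reduction for induced and coinduced modules}

For $u \in \ag$, put $\tilde{u} = u + \chi(u)$.
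We assign \emph{orders} to modes as follows, where $u \in \g_j$ and $\alpha \in \Delta_j$:
\begin{equation} \label{eq:orders}
\begin{array}{c|ccccc}
& \widetilde{u_n} & d & \varphi^{\alpha}_{(n)} & \varphi^{\alpha,*}_{(n)} & \text{generating modes of}\ \mathsf{G} \\ \hline
\text{order} & \frac12 - j & \frac12 & \frac12 - j & j - \frac12 & 0
\end{array}\ .
\end{equation}
This adapts to modules the filtration used for the vacuum complex in \cite[Sec.~4]{KW04}.

Set $K = \kk$ in $\UU(\ag)$.
If $u$ and $v$ are homogeneous, then every term of $[\tilde{u},\tilde{v}]$ has order less than the sum of the orders of $\tilde{u}$ and $\tilde{v}$, except for the constant $-\chi([u,v])$, which has exactly that order when it is non-zero.
The Poincar\'e--Birkhoff--Witt monomials in the $\tilde{u}$ of order at most $i$ therefore span an algebra filtration $F_i\UU(\ag)$, $i \in \frac12\ZZ$, that does not depend on the ordering of the factors.
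The symbols $\bar{u}$ of the $\tilde{u}$ satisfy the Heisenberg relations
\begin{equation} \label{eq:heis}
[\bar{u},\bar{v}] = -\chi([u,v]).
\end{equation}

\begin{lemma} \label{lem:gr}
Let $N$ be a Verma module and let $M$ be $\Ind N$ or $\Coind N$.
Put $V = \ag_-$ or $V = \ag_+^*$, respectively.
Then, $M$ is a filtered module with $\Gr M = \Sym(\fa_0) \otimes \Sym(V)$.
The symbol $\bar{u}$ acts by multiplication by $u$ if $u \in \fa_0$, by multiplication by an element of $V$ if $u \in \ag_-$, and as the derivation given by an element of $V^*$ if $u \in \ag_+$.
The resulting map $\ag_- \to V$ is bijective for $\Ind N$, while $\ag_+ \to V^*$ is bijective for $\Coind N$.
\end{lemma}
\begin{proof}
The functional $\chi$ vanishes on the Borel subalgebra of $A_0$, and $\ah$ has positive order.
Applying $F_i\UU(\ag)$ to the highest-weight vector of the Verma module $\Ind N$ thus gives the span of the monomials in $\ag_- \oplus \tilde{\fa}_0$ of order at most $i$.
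We filter $N$ in the same way.
The claims for $\Ind N$ now follow from \eqref{eq:heis}, since $\chi([u,v]) = 0$ unless $u$ and $v$ have opposite $x$-degrees.

Elements of $\Coind N$ are $(\ag_x \oplus \ag_-)$-linear maps $\psi \colon \UU(\ag) \to N$, with $(u\psi)(w) = \psi(wu)$.
Declare $\psi$ to have order at most $i$ if $\psi(F_j\UU(\ag)) \subseteq F_{i+j}N$ for all $j$.
This is a module filtration.
As $N$ is a filtered module, the condition need only be tested on monomials in $\ag_+$.
We therefore obtain the tensor product filtration on \eqref{eq:indcoind}, and $\Gr M$ is the corresponding coinduced module for \eqref{eq:heis}.
It has the stated form.
\end{proof}

We extend the filtration to $C(M)$ using \eqref{eq:orders}, giving order $0$ to $|A_0\rangle$ and to the vacuum of $\mathsf{G}$.
The quadratic terms of \eqref{eq:Q} have order $0$ and the cubic terms have order $-\frac12$.
Thus, $\D$ preserves the filtration and its symbol is
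\begin{equation} \label{eq:Dbar}
\overline{\D} = \sum_{e_{\beta} \in \fa} q_{\beta} \varphi^*_{\beta}, \quad \text{where} \quad
q_{\beta} = \begin{cases} \bar{e}_{\beta} + \Phi_{\beta} & \text{if}\ \alpha \in \Delta_{1/2}, \\ \bar{e}_{\beta} & \text{otherwise.} \end{cases}
\end{equation}

\begin{proposition} \label{prop:indcoind}
For every $N$ as above, the reductions of $\Ind N$ and $\Coind N$ are concentrated in degree $\iota(A_0)$.
Both vanish if $N$ is simple but not a Verma module.
If $N$ is a Verma module, then both are one-dimensional in the top $x$-degree of the complex.
This line generates $\qH^{\bullet}(\Ind N)$ and lies in every non-zero submodule of $\qH^{\bullet}(\Coind N)$.
\end{proposition}
\begin{proof}
Let $N$ be a Verma module.
By Lemma~\ref{lem:linear}, the cohomology of $\Gr C(M)$ is a polynomial algebra $\Sym(H)$, in ghost number $\iota(A_0)$, whose generators have negative $x$-degree.
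By Lemma~\ref{lem:conv}, the same concentration holds for $C(M)$ and $\Gr \qH^{\bullet}(M) = \Sym(H)$.
The filtration is finite in each $x$-degree.

Consider a normally ordered product of $r$ of the fields $J^v$ and $\Phi^{\alpha}$ in (W3), involving $q$ derivatives and having conformal weight $1+j$.
Its modes have order at most $1+j-q-\frac{r}{2}$.
This is at most $j$ for every term of $W^u - J^u$.
The ghost part of $J^u$ also has order $j$.
Hence, $W^u_{(n)}$ has order $j+\frac12$ and its symbol is $\overline{u_n}$.

For $\Ind N$, Lemma~\ref{lem:linear} says that the symbols of the negative-degree modes act as multiplication by a spanning set of $H$.
The top line therefore generates.
For $\Coind N$, it says that the symbols of the positive-degree modes span the constant derivations of $\Sym(H)$.
Only the top line is therefore annihilated by all these modes.
As degrees are bounded above, every non-zero submodule contains a non-zero vector with this property.

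We next use Kostant's theorem that the Whittaker homology $H_i(\tilde{\fa}_0,N)$ vanishes for $i>0$ and $N$ in category $\mathscr{O}$; see \cite{Kos78} and \cite[Sec.~2]{Ara07}.
For a Verma module, $H_0$ is one-dimensional.
Every Verma module contains a simple Verma module, so exactness shows that a simple non-Verma module has no Whittaker homology at all.
For such $N$, both reductions vanish by Lemma~\ref{lem:conv}.
The first assertion now follows by induction on the length of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Consider the modules that are bounded at $x$, have all graded pieces in category $\mathscr{O}$ for $\ag_x$, and have degrees in a fixed coset of the group generated by the degrees of $\ag$.
This group is discrete because $x$ is rational.
For a suitable coset, this class contains any given highest-weight module for $A_0$.
It is closed under subquotients.

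Fix an $x$-degree.
We show that $\qH^p(M)$ vanishes in this degree for all $p \ne \iota(A_0)$, by induction on the top degree of $M$.
If the latter is small enough, then the complex itself vanishes in the fixed degree.
Otherwise, let $N$ be the top piece of $M$.
The kernels and cokernels of the natural maps $\Ind N \to M$ and $M \to \Coind N$ have smaller top degree.
By Proposition~\ref{prop:indcoind}, the long exact sequences for the first map give the vanishing for $p > \iota(A_0)$.
Those for the second give it for $p < \iota(A_0)$.

Thus, $\qH^{\iota(A_0)}$ is exact on this class.
The module $L = L_{A_0}(\lambda)$ is a quotient of $\Ind N$ and a submodule of $\Coind N$, where $N$ is its top space.
The simple module $N$ fails to be a Verma module precisely when a root $\beta$ as in the statement exists, and then $\qH^{\bullet}(L) = 0$.
Otherwise, the three complexes agree in top degree.
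By Proposition~\ref{prop:indcoind}, $\qH^{\bullet}(L)$ is then generated by a line that lies in each of its non-zero submodules, so it is simple.
\end{proof}

\section{Reduction with wall-crossing} \label{sec:walls}

\subsection{Crossing a single wall}

In this subsection, $f$ is arbitrary.
Let $A$ and $A'$ be adjacent alcoves.
Let $\beta$ be the root of their common wall that is negative on $A$ and positive on $A'$, so that $\rho_{A'} = \rho_A + \beta$.

\begin{lemma} \label{lem:wall}
Let $\lambda$ be $A$-dominant and put $y = e_{\beta}$.
\begin{enumerate}
\item If $\beta$ is integral for $\lambda$, then $s_{\beta}\lambda$ is $A'$-dominant and $L_A(\lambda) \cong L_{A'}(s_{\beta}\lambda)$.
\item Otherwise, $\lambda$ is $A'$-dominant and there is an exact sequence
\begin{equation} \label{eq:wall}
0 \longrightarrow L_A(\lambda) \longrightarrow L_A(\lambda)_y \longrightarrow L_{A'}(\lambda) \longrightarrow 0.
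\end{equation}
If $\beta$ is also gauged, then $\qH^{p+1}(L_A(\lambda)) \cong \qH^p(L_{A'}(\lambda))$ for all $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dominance statements hold because $A' = s_{\beta}A$ and only $\pm\beta$ change sign.
Put $L = L_A(\lambda)$ and let $\mathfrak{r}$ be spanned by $\ah$, $y$ and $y' = e_{-\beta}$.
In case 1, the pairing of $\lambda$ with the simple coroot $-\beta^{\vee}$ of $A$ is a positive integer, so $L$ is $\mathfrak{r}$-integrable.
A vector of weight $s_{\beta}(\lambda-\rho_A) = s_{\beta}\lambda - \rho_{A'}$ is then a highest-weight vector for $A'$.

In case 2, $y'$ is locally nilpotent on $L$ and $\beta^{\vee}$ has no integer eigenvalues.
Hence, $L$ is a direct sum of simple Verma modules for $\mathfrak{r}$.
It follows that $y$ is injective and that $S = L_y/L$ is a direct sum of simple Verma modules for the opposite Borel subalgebra of $\mathfrak{r}$.
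On such modules, the functor $T \colon P \mapsto P_{y'}/P$ is exact and annihilates only $0$.

Checking on each summand, we see that $T(S)$ has the same character as $L$.
It thus has a highest-weight vector of weight $\lambda-\rho_A$, so has $L$ as a subquotient, and so is isomorphic to $L$.
Therefore, $S$ is simple.
If $v$ is the highest-weight vector of $L$, then the class of $y^{-1}v$ is annihilated by $y$.
It also has maximal $x$-degree, for $x$ a generic point of the common face of $A$ and $A'$.
It is thus a highest-weight vector for $A'$, of weight $\lambda - \rho_{A'}$.
This proves \eqref{eq:wall}.
If $\beta$ is gauged, then the middle term has zero reduction, by Lemma~\ref{lem:vanish}.
\end{proof}

\subsection{The Borel--Weil--Bott theorem}

Let $f$ again have standard Levi type.
We call an alcove $A \subset \mathcal{C}$ \emph{aligned} with a base alcove $A_0$ if every wall separating them is the wall of a gauged root.
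For such a gauged root $\beta$, put $\eps(\beta) = 1$ if $\beta$ is positive on $A_0$ and $\eps(\beta) = -1$ otherwise.

\begin{theorem} \label{thm:BWB}
Let $\lambda$ be $A$-dominant.
If $A \not\subset \mathcal{C}$, then $\qH^{\bullet}(L_A(\lambda)) = 0$.
Suppose instead that $A$ is aligned with $A_0$.
Then, the reduction vanishes if some Levi root is integral for $\lambda$.
Otherwise, it is simple and concentrated in degree
\begin{equation} \label{eq:degree}
p = \iota(A_0) + \sum_{\beta} \eps(\beta),
\end{equation}
where the sum is over the non-integral gauged roots whose walls separate $A$ from $A_0$.
It is isomorphic to $\qH^{\iota(A_0)}(L_{A_0}(\lambda^{\flat}))$, where $\lambda^{\flat}$ is the $A_0$-dominant weight in the orbit of $\lambda$ under its integral Weyl group.
\end{theorem}
\begin{proof}
If $A \not\subset \mathcal{C}$, then some constrained root is positive on $A$ and Lemma~\ref{lem:vanish} applies.
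Otherwise, join $A$ to $A_0$ by a minimal gallery.
This crosses each separating wall once and crosses no other wall.
Apply Lemma~\ref{lem:wall} at each step, exchanging the roles of the two alcoves when $\eps(\beta) = -1$.
An integral wall reflects the weight and preserves the degree.
A non-integral wall preserves the weight and contributes $\eps(\beta)$ to \eqref{eq:degree}.
The set of integral roots never changes and we arrive at $L_{A_0}(\lambda^{\flat})$.
Since $\lambda^{\flat}$ is $A_0$-dominant, the vanishing condition of Theorem~\ref{thm:base} says precisely that some Levi root is integral.
\end{proof}

No root in $\Delta_0$ vanishes on $\h^f$, because $\fl \cap \g_0 = \h$.
A generic rational $z \in \h^f_{\RR}$ therefore defines a system of positive roots
\begin{equation} \label{eq:positive}
\Delta_+ = \Delta_{>0} \cup \{\alpha \in \Delta_0 \mid \alpha(z) > 0\}.
\end{equation}
Put $x = \xi + \eps z$, with $\eps>0$ small and rational.

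\begin{corollary} \label{cor:KRW}
Let $L$ be an admissible highest-weight module with respect to \eqref{eq:positive}, with $\rho$-shifted highest weight $\lambda$.
If some Levi root is integral for $\lambda$, then $\qH^{\bullet}(L) = 0$.
Otherwise, $\qH^{\bullet}(L)$ is simple and concentrated in degree
\[
-\#\{ \alpha - n\delta \ \text{integral for}\ \lambda \mid \alpha \in \Delta_{>0},\ 0 < n < \alpha(x) \}.
\]
\end{corollary}
\begin{proof}
The point $x$ defines a base alcove $A_0$.
Each $\alpha \in \Delta_+$ with $\alpha(\xi) \le \frac12$ takes values in $(0,1)$ on both $A_0$ and the fundamental alcove.
The separating walls are thus those of the roots $\alpha - n\delta$ with $\alpha \in \Delta_{\ge1}$ and $0<n<\alpha(x)$.
These are gauged and have $\eps(\beta) = 1$.
By \eqref{eq:iota}, there are $-\iota(A_0)$ of them.
Now apply Theorem~\ref{thm:BWB}.
\end{proof}

\subsection{Reduction and twisted localisation}

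Assume now that the good grading is a $\ZZ$-grading.
Call $\beta = \alpha+n\delta$ \emph{closed} if $\alpha \in \Delta_{>0}$ or $e^{\alpha} \in \g_0^f$.
By (W1), $Y = J_{\beta}$ then commutes with $\D$ and defines a mode of $\Wk$.
For a $\Wk$-module $P$, let $P_Y^s$ be the localisation $P_Y$, with the action of each mode twisted by the analogue of \eqref{eq:Theta} for $Y$.

\begin{proposition} \label{prop:loc}
Let $\beta$ be closed, $y = e_{\beta}$ and $Y = J_{\beta}$.
For every module $M$ and all $s$ and $p$, we have
\[
\qH^p(M_y^s) \cong \qH^p(M)_Y^s.
\]
In particular, this is $\qH^p(M)$ if $\beta$ is constrained and is $0$ if $\beta$ is gauged.
\end{proposition}
\begin{proof}
The operator $Y - y = e_{\beta}^{\gh}$ is locally nilpotent and commutes with $y$.
Hence, $Y$ is invertible on $C(M_y)$, and it is locally nilpotent on the kernel and cokernel of $C(M) \to C(M_y)$.
Thus, $C(M_y) = C(M)_Y$.
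Localisation is exact, which settles the case $s=0$.

For general $s$, define an invertible operator on $C(M_y)$ by
\[
G_s = (Yy^{-1})^s = \sum_{i\ge0} \binom{s}{i} \bigl(e_{\beta}^{\gh} y^{-1}\bigr)^i.
\]
Let $X$ be a mode of $\Vk \otimes \Lambda$ and let $X^{(s)}$ denote its action on $C(M_y^s)$.
As in Lemma~\ref{lem:smooth}, $(\ad Y)^i(X) = 0$ for large $i$.
We claim that
\begin{equation} \label{eq:conjugate}
G_s X^{(s)} G_{-s} = \sum_{i\ge0} \binom{s}{i} (\ad Y)^i(X)\, Y^{-i}.
\end{equation}
For $s \in \ZZ$, both sides equal $Y^s X Y^{-s}$.
On any given vector, both sides are polynomial in $s$, by Lemma~\ref{lem:smooth}.
The claim follows.

Taking $X = \D$ shows that $G_s$ is an isomorphism of complexes $C(M_y^s) \to C(M_y)$.
Taking $X$ to be a mode of a closed field shows that it induces the required isomorphism of $\Wk$-modules.
Finally, if $\alpha \in \Delta_{>0}$, then $Y$ acts on cohomology as the scalar $-\chi(e_{\beta})$, by (W1).
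\end{proof}

\section{Applications to the category of weight modules} \label{sec:apps}

\subsection{Simple weight modules at admissible levels}

Let $\mathfrak{z}(\g_0)$ be the centre of $\g_0$.

\begin{definition}
A good $\ZZ$-grading for a nilpotent $f$ of standard Levi type has \textnormal{hook type} if $\h = \h^f + \mathfrak{z}(\g_0)$ and, for each $\alpha \in \Delta_0$, at least one of $e^{\pm\alpha}$ commutes with $f$.
\end{definition}

\noindent Principal nilpotents have hook type for every $\g$.
So does the nilpotent $f = \sum_{i<a} E_{i+1,i}$ of $\mathfrak{sl}_n$, whose partition is $(a,1^{n-a})$, when $\xi$ is the traceless part of $\operatorname{diag}(a-1,\dots,1,0,\dots,0)$.
Indeed, $\g_0$ then has one non-trivial block, with indices $a,\dots,n$, and $f$ commutes with $E_{ij}$ for $i \ge a$ and $j>a$.
Moreover, $\h^f$ and $\mathfrak{z}(\g_0)$ consist of the diagonal matrices that are constant on the indices $1,\dots,a$ and $a,\dots,n$, respectively.

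\begin{theorem} \label{thm:hook}
Assume hook type and let $M$ be a simple weight module.
Then, $M$ is obtained from some $L_A(\lambda)$ by finitely many twisted localisations along closed roots.
Each $\qH^p(M)$ is obtained from $\qH^p(L_A(\lambda))$ by the corresponding twisted localisations.
If $\kk$ is admissible and $M$ is an $\Lk$-module, then Theorem~\ref{thm:BWB} applies to $L_A(\lambda)$.
In this case, $\qH^{\bullet}(M)$ is zero or is concentrated in the single degree \eqref{eq:degree}.
\end{theorem}
\begin{proof}
For every root $\beta$, at least one of $\pm\beta$ is closed.
Apply Lemma~\ref{lem:deloc} along closed roots until no cuspidal root remains.
By Theorem~\ref{thm:known}, the result is some $L_A(\lambda)$.
The second statement is Proposition~\ref{prop:loc}.

If $M$ is an $\Lk$-module, then so is $L_A(\lambda)$, by Lemma~\ref{lem:smooth}.
For $\kk$ admissible, $\lambda$ is therefore $A$-dominant.
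It remains to see that every alcove $A \subset \mathcal{C}$ is aligned.
Write a generic rational point of $A$ as $x + c$, with $x \in \xi + \h^f_{\RR}$ and $c \in \mathfrak{z}(\g_0)$.
Then, $x$ defines a base alcove $A_0$.
The roots $\alpha+n\delta$ with $\alpha \in \Delta_0$ take the same non-zero values at $x$ and $x+c$.
The constrained roots are negative on both alcoves.
Every other wall belongs to a gauged root.
\end{proof}

\begin{theorem} \label{thm:principal}
Theorem~\ref{main:principal} holds.
When its three conditions are met, $\lambda$ may be chosen in its $W_x$-orbit so that
\[
\qH_-^p(M) \cong \qH_-^0\bigl(L_{A_-}(\lambda^{\flat})\bigr).
\]
Here, $A_-$ is the negative of the fundamental alcove and $\lambda^{\flat}$ is the $A_-$-dominant weight in the orbit of $\lambda$ under its integral Weyl group.
\end{theorem}
\begin{proof}
By \eqref{eq:minus}, we may translate all previous results by $-\xi$.
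The constrained roots become the $\alpha_i$ and the Levi roots become the roots of $\g$.
The cone $\mathcal{C}$ becomes the antidominant chamber.
The base alcove becomes $A_-$, for which the reduction lies in degree $0$.

If condition 1 fails, then some $e_{\alpha_i}$ is locally nilpotent on $M$.
If condition 2 fails, then some gauged root is cuspidal.
In both cases, the reduction vanishes by Lemma~\ref{lem:vanish}.

Assume therefore that both conditions hold.
The $\alpha_i$ vanishing at $x$ are then mutually orthogonal, so their root vectors commute.
The construction of Theorem~\ref{thm:hook} localises only along these constrained roots.
It produces a module $L_A(\lambda')$, with $x \in \overline{A}$ and $\lambda' \in W_x\lambda$, that has the same reduction as $M$.
As $W_x$ fixes both $0$ and $x$, neither condition 3 nor \eqref{eq:maindegree} changes if we replace $\lambda$ by $\lambda'$.

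If $\alpha_i(x) = 0$, then $e_{\alpha_i}$ is fixed by all the twists used, so it is still injective on $L_A(\lambda')$.
Thus, every $\alpha_i$ is negative on $A$ and $A \subset \mathcal{C}$.
No root of $\g$ separates $A$ from $A_-$, and the roots vanishing at $x$ are roots of $\g$.
The separating walls are therefore those of the roots $\beta = \alpha+n\delta$ with $\beta(0) > 0 > \beta(x)$.
These have $\alpha(x)<0$, so $\alpha$ is positive, $\beta$ is gauged and $\eps(\beta) = 1$.
The result now follows from Theorem~\ref{thm:BWB}.
\end{proof}

By \cite{Ara07}, the module $\qH_-^0(L_{A_-}(\lambda^{\flat}))$ is the simple highest-weight module labelled by the Weyl orbit of the finite part of $\lambda^{\flat}$.

\subsection{Exactness} \label{sec:exact}

\begin{proof}[Proof of Theorem~\ref{main:exact}]
We keep the translated conventions of the last proof.
By Theorem~\ref{thm:hook} and Proposition~\ref{prop:loc}, the reduction of a simple weight module $M$ is zero or agrees with that of some $L_A(\lambda)$ with $A \subset \mathcal{C}$.
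If $M$ is bounded at $0$, then we may take $0 \in \overline{A}$, so $A = A_-$.
Part 2 thus follows from Theorem~\ref{thm:base} and induction on length.

For part 1, it suffices to prove the following claim for every $A \subset \mathcal{C}$: if $P$ is $\ah$-semisimple and locally finite for $\widehat{\mathfrak{n}}_A$, then $\qH_-^p(P) = 0$ for $p<0$.
Such a module is a directed union of modules having finite filtrations by highest-weight modules.
We may therefore assume that $P$ is highest-weight.
For $A = A_-$, the claim is Theorem~\ref{thm:base}.

We induct on the number of walls separating $A$ from $A_-$.
Choose an adjacent alcove $A'$ that is closer to $A_-$, and let $\beta = \alpha+n\delta$ and $y$ be as in Lemma~\ref{lem:wall}.
Then, $\beta(0) > 0$ and $\beta$ is negative on $A$, so $\alpha$ is positive and $\beta$ is gauged.
Consider the exact sequence
\[
0 \longrightarrow P' \longrightarrow P \longrightarrow P_y \longrightarrow P'' \longrightarrow 0.
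\]
The modules $P'$ and $P''$ are bounded at a generic point of the common face, and $y$ is locally nilpotent on both.
They are thus locally finite for $\widehat{\mathfrak{n}}_{A'}$, so the claim holds for them.
Lemma~\ref{lem:vanish} gives $\qH_-^p(P/P') \cong \qH_-^{p-1}(P'')$, and the claim for $P$ follows.

For part 3, start with an $A_-$-dominant $\lambda$ for which no root of $\g$ is integral.
For $\Vk$, take one with no integral roots at all.
For $\Lk$, take a weight $\lambda^{\flat}$ supplied by Theorem~\ref{thm:principal}.
In both cases, infinitely many of the roots $\alpha_1 + n\delta$, $n>0$, are non-integral, because integrality is periodic in $n$ at rational levels.
Follow a generic ray from $A_-$ in the direction $-\xi$, applying Lemma~\ref{lem:wall} at each wall.
Wall-crossing preserves $\Lk$-modules, by Lemma~\ref{lem:smooth}.
The reduction stays non-zero, and its degree increases by $1$ at each non-integral wall.
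Every degree $p \ge 0$ therefore occurs.
At the first such wall, \eqref{eq:wall} gives a surjection from a module with zero reduction onto one with $\qH_-^0 \ne 0$.
\end{proof}

\subsection{Costandard $\mathsf{L}_{\kk}(\sltwo)$-modules}

Let $\kk = -2+\uu/\vv$ be admissible, with $\vv>1$, and let $1 \le r < \uu$ and $1 \le s < \vv$.
We use the notation of \cite{FFR26}.
Thus, $\gamma = \gamma^{\xi}$, the module $\mathcal{D}^+_{r,s}$ is simple of highest weight $r-1-s\uu/\vv$, and $\mathcal{D}^-_{r,s}$ is its conjugate.
The reducible standard and costandard modules, $\mathcal{R}^-_{r,s}$ and $\mathcal{R}^+_{r,s}$, are the non-split extensions
\begin{equation} \label{eq:Rpm}
0 \longrightarrow \mathcal{D}^{\pm}_{r,s} \longrightarrow \mathcal{R}^{\pm}_{r,s} \longrightarrow \mathcal{D}^{\mp}_{\uu-r,\vv-s} \longrightarrow 0.
\end{equation}
The simple modules of the Virasoro minimal model are denoted by $L^{\mathsf{Vir}}_{r,s}$.

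\begin{corollary} \label{cor:costandard}
Let $\ell \ge 1$ and write $s+\ell = m\vv+s'$, with $0 \le s' < \vv$.
Put $r' = r$ if $m$ is even and $r' = \uu-r$ if $m$ is odd.
Then,
\[
\qH_-^p\bigl(\gamma^{-\ell}(\mathcal{R}^+_{r,s})\bigr) \cong
\begin{cases} L^{\mathsf{Vir}}_{r',s'} & \text{if}\ s' \ne 0\ \text{and}\ p \in \{\ell-m-1,\ \ell-m\}, \\ 0 & \text{otherwise.} \end{cases}
\]
Moreover, $\qH_-^{\bullet}(\gamma^{\ell}(\mathcal{R}^+_{r,s})) = 0$ and $\qH_-^p(\mathcal{R}^+_{r,s}) \cong \delta_{p,0} L^{\mathsf{Vir}}_{r,s}$.
\end{corollary}
\begin{proof}
The minus reduction of $\gamma^{-\ell}(\mathcal{D}^+_{r,s})$ constrains the root $\alpha-\ell\delta$ of $\mathcal{D}^+_{r,s}$.
The walls to be crossed are those of $\alpha - j\delta$, $0<j<\ell$, and
\[
\langle \lambda, (\alpha-j\delta)^{\vee} \rangle = r - (s+j)\uu/\vv.
\]
By Theorem~\ref{thm:BWB}, the reduction vanishes if $s'=0$.
Otherwise, $m$ of these walls are integral, so it lies in degree $\ell-m-1$.
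Each reflection replaces $(r,s)$ by $(\uu-r,s-\vv)$ in this formula.
The final pairing with the constrained coroot is thus $c = r'-s'\uu/\vv$.
The top vector has conformal weight $(c^2-(\kk+1)^2)/(4(\kk+2))$, which identifies the reduction as $L^{\mathsf{Vir}}_{r',s'}$.

The module $\gamma^{-\ell}(\mathcal{R}^-_{\uu-r,\vv-s})$ has zero reduction \cite{ACGY21,FFR26}.
By \eqref{eq:Rpm}, the reduction of $\gamma^{-\ell}(\mathcal{D}^-_{\uu-r,\vv-s})$ is therefore that of $\gamma^{-\ell}(\mathcal{D}^+_{r,s})$, placed one degree higher.
The connecting maps for $\mathcal{R}^+_{r,s}$ then vanish for degree reasons, which proves the first formula.

Finally, $e_0$ is locally nilpotent on $\gamma^{\ell}(\mathcal{R}^+_{r,s})$ and on $\mathcal{D}^+_{r,s}$, so their reductions vanish.
Hence, $\mathcal{R}^+_{r,s}$ has the same reduction as $\mathcal{R}^-_{\uu-r,\vv-s}$, which is $L^{\mathsf{Vir}}_{r,s}$ in degree $0$ \cite{FFR26}.
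\end{proof}

\subsection{A reducible reduction}

We finish by showing that Corollary~\ref{cor:KRW} does not extend to all nilpotents.
The example is suggested by the way component groups permute the simple modules of finite W-algebras \cite{Los11}, but the proof is direct.

\begin{theorem} \label{thm:G2}
Let $\g = G_2$ and let $f$ be subregular, with its Dynkin grading.
Let $\kk = -4+\uu/\vv$, where $\uu,\vv \ge 4$ are coprime and $3 \nmid \vv$.
Then, there is an admissible highest-weight module of level $\kk$ whose reduction is neither zero nor simple.
\end{theorem}
\begin{proof}
Let $\alpha$ and $\sigma$ be the long and short simple roots, so that $\alpha(\xi) = 1$ and $\sigma(\xi) = 0$.
Then, $\g_0 \cong \mathfrak{gl}_2$ and $\g_1^*$ is its module of binary cubics.
Since $[\g_0,f] = \g_{-1}$, the functional $\chi$ is a cubic with three distinct zeros in $\mathbb{P}^1$.
Let $A$ be the alcove containing $(1-\eps)\xi + \eps^2\sigma^{\vee}$.
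The only wall separating it from the fundamental alcove is that of the gauged root $2\alpha+3\sigma-\delta$.
By Lemma~\ref{lem:wall}, it suffices to find an $A$-dominant $\lambda$, in the affine Weyl orbit of the shifted vacuum weight, such that $L_A(\lambda)$ has reducible reduction.

The integral roots of the shifted vacuum weight are the $\alpha'+n\vv\delta$, with $\alpha' \in \Delta$ and $n \in \ZZ$.
Define a coweight $\eta$ by $\alpha(\eta)=0$ and $\sigma(\eta)=1$.
As $\vv \ge 4$, every positive integral root is positive at $\eta$, except that $\alpha$ vanishes there.
Choose an element of the affine Weyl group sending $\eta$ to $\xi$ and $\alpha$ to $\delta-\alpha$, and let $\lambda$ be the image of the shifted vacuum weight.
Then, $\lambda$ is $A$-dominant, $\pm(\delta-\alpha)$ are its only integral roots vanishing at $\xi$, and $\langle \lambda, (\delta-\alpha)^{\vee} \rangle = 1$.

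Grade everything by $\xi$-degree.
The top space $N$ of $L_A(\lambda)$ is a quotient of Verma modules $Z/Z'$ for $\ag_{\xi}$, whose highest weights differ by $\delta-\alpha$.
The top piece of $\qH^{\iota(A)}(L_A(\lambda))$ is $N/\tilde{\fa}_0 N$, where $\fa_0 \cong \g_{>0}$.
Write $Z = \UU(\fa_0) \otimes Z_0$ and $Z' = \UU(\fa_0) \otimes Z_0'$.
Here, $Z_0$ and $Z_0'$ are Verma modules for $\g_0$, with $\sltwo$-weights $n \notin \ZZ$ and $n-3$.
The top piece is thus the cokernel of
\[
Z_0' \hookrightarrow \g_1 \otimes Z_0 \xrightarrow{\ -\chi \otimes 1\ } Z_0.
\]

Realise $Z_0$ on $\CC[w]$ through the operators $\partial$, $n-2w\partial$ and $nw-w^2\partial$.
Realise $Z_0'$ in the same way, and realise $\g_1^*$ on the polynomials of degree at most $3$.
As $n \notin \ZZ$, the $\sltwo$-homomorphism $\g_1^* \otimes Z_0' \to Z_0$ is unique up to scale, so it is given by multiplication.
The top piece is therefore $\CC[w]/(\pi)$, where $\pi$ has degree $2$ or $3$ and simple zeros.

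The space $Z_0 \otimes |A\rangle$ is annihilated by the modes of the $J^u$, $u \in \g_{\le0}$, of positive $\xi$-degree.
It is also annihilated by those of degree zero with $u \in \g_{<0}$, since it has the lowest eigenvalue of $\xi$ in the top piece of the complex.
By (W2) and (W3), every degree-zero product of modes of $\Wk$ thus acts on it through $\UU(\g_0)$, that is by a differential operator with polynomial coefficients.

These operators preserve the ideal $(\pi)$.
Let $w_1$ be a zero of $\pi$.
Any polynomial vanishing at $w_1$ agrees there with a multiple of $\pi$ to arbitrarily high order, so they also preserve $(w-w_1)$.
The non-zero proper subspace $(w-w_1)/(\pi)$ of the top piece therefore generates a proper submodule.
\end{proof}

\appendix

\section{Convergence of the filtration} \label{app:conv}

We use the notation of Section~\ref{sec:base}.
The generators of $\tilde{\fa}_0$ have negative order, so the filtration on $C(M)$ is not bounded below, even in a fixed $x$-degree.
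The following lemma replaces boundedness.

\begin{lemma} \label{lem:conv}
Let $M$ be $\Ind N$ or $\Coind N$, and let $C$ be the part of $C(M)$ of a fixed $x$-degree.
\begin{enumerate}
\item If $H_{\bullet}(\tilde{\fa}_0,N) = 0$, then $C$ is acyclic.
\item If $N$ is a Verma module, then $F_iC$ is acyclic for all $i \ll 0$. If, moreover, $H^{\bullet}(\Gr C)$ lies in one ghost number, then so does $H^{\bullet}(C)$. Its filtration is then exhaustive and bounded below, and $\Gr H^{\bullet}(C) = H^{\bullet}(\Gr C)$ compatibly with filtered chain maps.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $C = R \otimes P$.
Here, $R = N \otimes \bigwedge \fa_0$ is the Chevalley--Eilenberg complex for $H_{\bullet}(\tilde{\fa}_0,N)$, formed with the ghosts $\varphi_{\beta}$ of $x$-degree zero.
The space $P$ is formed from the first factor of \eqref{eq:indcoind} and the ghost modes of negative degree.
It is finite-dimensional and has a basis of monomials.
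We grade it by ghost number and by $\xi$-weight, where $\varphi^{\alpha}$ and $\varphi^{\alpha,*}$ have weights $\pm\alpha(\xi)$ and $\mathsf{G}$ has weight $0$.

A term of $\D$ can lower the ghost number of $P$ only through a factor $\varphi_{\beta}$ of non-zero $x$-degree.
As $\D$ has degree $0$, such a term also contains a $\varphi^*$ of non-zero degree.
Thus, no term lowers this ghost number overall.
The terms that preserve it are the differential of $R$ and the terms in which $\fa_0$ acts on $P$.
The latter strictly raise the $\xi$-weight of $P$.
Ordering lexicographically by ghost number and $\xi$-weight therefore gives a finite filtration of $C$ whose subquotients are sums of shifted copies of $R$.
This proves part 1.

For part 2, the induced finite filtration of $F_iC$ has subquotients $F_{i-o}R$, where $o$ runs over the orders of the basis monomials of $P$.
It suffices to show that $F_iR$ is acyclic for $i<0$.
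Now, $R = \UU(\tilde{\fa}_0) \otimes \bigwedge \fa_0$.
Filter $F_iR$ by the number of factors in a monomial, a filtration that is exhaustive and bounded below.
The associated graded complex is the direct summand of the Koszul complex $\Sym(\fa_0) \otimes \bigwedge \fa_0$ spanned by the monomials of order at most $i$.
This does not contain $1$, so it is acyclic.

Finally, suppose that $H^{\bullet}(\Gr C)$ lies in one ghost number.
Ascending induction on $i$ shows that each $H^{\bullet}(F_iC)$ lies in that ghost number too, and that
\[
0 \longrightarrow H^{\bullet}(F_{i-1/2}C) \longrightarrow H^{\bullet}(F_iC) \longrightarrow H^{\bullet}(\Gr_i C) \longrightarrow 0
\]
is exact.
Taking the union over $i$ completes the proof.
\end{proof}

\section{Cohomology calculations} \label{app:cohom}

Let $M$ and $V$ be as in Lemma~\ref{lem:gr}.
Let $B$ be the direct sum of $V$ and the span of the creation modes of $\mathsf{G}$.
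Extend $e_{\beta} \mapsto q_{\beta}$, see \eqref{eq:Dbar}, to a linear map $q$ on $\fa$.
Its values commute with one another.
The space $I_- = q(\fa_-)$ consists of multiplications by elements of $B$, and $I_+ = q(\fa_+)$ consists of derivations given by elements of $B^*$.
Set
\[
H = I_+^{\perp}/I_-, \quad \text{so that} \quad H^* = I_-^{\perp}/I_+.
\]
Let $\ag^f_{\pm}$ denote the parts of $\g^f[t^{\pm1}]$ of positive and negative $x$-degree.

\begin{lemma} \label{lem:linear}
The cohomology of $(\Gr C(M), \overline{\D})$ is $\Sym(H)$, in ghost number $\iota(A_0)$.
The assignment $u \mapsto \bar{u}$ induces a surjection $\ag^f_- \to H$ when $M = \Ind N$, and a surjection $\ag^f_+ \to H^*$ when $M = \Coind N$.
\end{lemma}
\begin{proof}
Generate $\Lambda$ from $|A_0\rangle$.
By Lemma~\ref{lem:gr} and \eqref{eq:Dbar}, $\Gr C(M)$ is then the free graded-commutative differential algebra on the direct sum of the complexes
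\[
\fa_0 \xrightarrow{\ \mathrm{id}\ } \fa_0 \quad \text{and} \quad \fa_- \xrightarrow{\ q\ } B \xrightarrow{\ q^*\ } \fa_+^*.
\]
In each, the second term has ghost number $0$ relative to $|A_0\rangle$.

Suppose that $u \in \fa_{\pm}$ is homogeneous and $q(u) = 0$.
Then, $\bar{u}$ acts as zero, so \eqref{eq:heis} gives $\chi([u,\ag]) = 0$.
This means that $u \in \g^f[t^{\pm1}]$, so $u=0$ because the grading is good.
Thus, $q$ is injective on $\fa_-$ and $q^*$ is surjective.
The first claim now follows from the K\"unneth formula.

If $u \in \ag^f_{\pm}$, then $\bar{u}$ commutes with $q(\fa)$, by \eqref{eq:heis}, so the two maps are defined.
Take the lower sign for $\Ind N$ and the upper sign for $\Coind N$.
By Lemma~\ref{lem:gr}, a homogeneous element of $I_{\mp}^{\perp}$ has the form $\bar{u} + \Phi$, with $u \in \ag_{\pm}$ and $\Phi$ a combination of generating modes of $\mathsf{G}$.
Modulo $I_{\pm}$, we may assume that $\Phi = 0$ and that $u \in \g_{\le1/2}[t^{\pm1}]$.
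Commuting with $I_{\mp}$ then gives $\chi([u,\fa]) = 0$.
In other words, $[f,u]$ is orthogonal to $\fa$, so it lies in $\g_{\ge0}[t^{\pm1}]$.
It also lies in $\g_{<0}[t^{\pm1}]$.
Hence, $[f,u] = 0$ and $u \in \ag^f_{\pm}$.
\end{proof}

\end{document}
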